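\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{ex}[theo]{Example}
\newtheorem{hyp}[theo]{Assumptions}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\title[Critical steady states and the $\Phi^4$ measure]{Critical steady states of the Glauber--Kawasaki dynamics: convergence to the $\Phi^4$ measure using a Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider one-dimensional spin systems which combine fast stirring with finite-range spin flips. They are in general not reversible, and their invariant law is not explicit. We prove that at the critical point the rescaled magnetization field under this law converges to the $\Phi^4$ measure.

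The error is $O(n^{-1/12+\eps})$ on a ring of $n$ sites. The bound is uniform from the regime where only the total magnetization is critical up to rings as long as the correlation length. Starting from any configuration, the dynamics is also shown to be close to a stochastic Allen--Cahn equation.

The proof treats the spin system as a discretization of this SPDE, and uses the Poisson equation method of Br\'ehier and Kopec, both to estimate the error and to obtain the a priori bounds.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the invariant law of a non-reversible spin system at its critical point. Spins $\sigma_x=\pm1$ sit on the ring $\Z_n=\Z/n\Z$ and evolve with the generator
\begin{equation}\label{gen}
L^nu(\sigma)=\kappa n^2\sum_{y}\bigl[u(\sigma^{y,y+1})-u(\sigma)\bigr]+\sqrt n\sum_{y}c_n(\tau_y\sigma)\bigl[u(\sigma^{y})-u(\sigma)\bigr].
\end{equation}
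Here $\sigma^{y,y+1}$ is obtained by exchanging two neighbours, $\sigma^y$ by flipping one spin, $\tau_y$ is the shift, and the rate $c_n$ is local and symmetric under $\sigma\mapsto-\sigma$. This is the Glauber--Kawasaki dynamics of De Masi, Ferrari and Lebowitz \cite{DFL}. After a change of time, flips have rate of order one and exchanges have rate $N^2=\kappa n^{3/2}$.

On rings with $n\asymp N$ sites, the magnetization follows a reaction-diffusion equation $\partial_tm=\partial^2m+F(m)$, with Gaussian fluctuations \cite{DFL}. The critical point is the pitchfork bifurcation $F(m)\simeq-bm^3$. There, power counting suggests that correlations extend over $N^{4/3}$ sites, which corresponds to a fixed $\kappa$ in \eqref{gen}, and that $n^{1/4}\sigma$ is described by
\begin{equation}\label{spde}
dY=\bigl(\kappa\,\partial^2Y+\theta Y-bY^3\bigr)dt+2\sqrt{\bar c}\,dW
\end{equation}
on the circle, with $dW/dt$ a space-time white noise. The invariant law $\pi$ of \eqref{spde} is the $\Phi^4$ measure. That the steady state of \eqref{gen} should converge to this equilibrium measure is an instance of the prediction of Grinstein, Jayaprakash and He \cite{GJH}: the critical behaviour of a spin system with up-down symmetry does not depend on detailed balance. We refer to \cite{GLP} for the related conjectures on nonlinear fluctuations.

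The $\Phi^4$ dynamics has been derived from the reversible Ising model with Kac interaction, in \cite{BPRS,FR} for dimension one and in \cite{MW,GMW} for dimensions two and three. The Gibbs measure is treated in \cite{HI} in dimension two. Two features of that model are missing in \eqref{gen}:
\begin{itemize}
\item the invariant law is now unknown, and so is the size of its fluctuations;
\item the drift is no longer a function of a long-range average. The microscopic nonlinearity, of order one, must be replaced by such a function with an error $o(n^{-3/4})$.
\end{itemize}

The relative entropy method of Yau \cite{Yau}, in the sharp form due to Jara and Menezes \cite{JM}, has led to Gaussian limits away from equilibrium; see \cite{GJMM} for steady states of reaction-diffusion models and \cite{LS} for a recent development. The closest works at the critical point are those of Dagallier and Landim \cite{DL} on the dynamics, and of Cardoso, Landim and Tsunoda \cite{CLT} on the steady state. They concern rings with $n\asymp N$. In that regime a single observable, the total magnetization, is non-Gaussian, and the limit is a one-dimensional diffusion or its invariant law. To our knowledge, neither \eqref{spde} nor $\pi$ has been derived from this model.

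Our approach comes from numerical analysis. Br\'ehier and Kopec \cite{BK}, extending \cite{MST}, compare the invariant laws of a scheme with that of an SPDE. They apply the generator of the scheme to the solution of the Poisson equation of a finite-dimensional approximation of the SPDE, for which they prove bounds independent of the dimension. No information on the long-time behaviour of the scheme is needed, apart from moment bounds. We regard \eqref{gen} as such a scheme. This requires two additions:
\begin{itemize}
\item the moment bound is not available beforehand. We deduce it from the Poisson equation for the observable $|X|_{L^2}^2$, whose solution has an almost bounded gradient because of the cubic damping;
\item the irregular terms, handled in \cite{BK} by Malliavin calculus, are handled here by a dyadic replacement argument in the spirit of \cite{GJ}. The up-down symmetry gives a gain at every scale.
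\end{itemize}

Let $X^n$ be the field $n^{1/4}\sigma$, averaged over a window of vanishing width. Our main result, Theorem \ref{th}, states that for smooth $\phi$, any initial configuration and any $t>0$
$$\Bigl|\frac1t\int_0^t\E\phi(X^n_s)\,ds-\int\phi\,d\pi\Bigr|\le Cn^{\eps}\Bigl(n^{-1/12}+\frac1t\Bigr).$$
In particular the steady state converges to $\pi$. The bound is uniform for $N\lesssim n\lesssim N^{4/3}$, so it covers the regime of \cite{DL,CLT} and the whole crossover to the field theory. We assume neither attractiveness nor smallness of the flip rates. We do not treat infinite volume or higher dimensions, and we do not expect the exponent $1/12$ to be optimal.

Section \ref{sass} contains the assumptions. The field $X^n$ and an auxiliary diffusion are defined in Section \ref{sdef}, and the long-time behaviour of the latter is studied in Section \ref{serg}. The results are stated in Section \ref{sres}. Section \ref{sdesc} presents the tools and the decomposition of the error, and Section \ref{sproof} the estimates. The Poisson equation is studied in the Appendix.

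\section{Notations and assumptions}\label{sass}

Let $\T=\R/\Z$ and $H=L^2(\T)$. We write $|\cdot|_p$ for the norm of $L^p(\T)$ and $|\cdot|=|\cdot|_2$. Functions on $\Z_n$ are identified with step functions on $\T$; they form a subspace $H_n$ of $H$. We set $\delta_x=n\mathbf 1_{\{x\}}$, so that $|\delta_x|_1=1$.

\subsection{Test functions}
A function $\phi\in\mathcal C^3(H)$ is \emph{admissible} if
$$\|\phi\|:=|\phi(0)|+|D\phi(0)|+\sup_H\|D^2\phi\|+\sup_H\|D^3\phi\|<\infty.$$
Such a function has at most quadratic growth, and its gradient has at most linear growth. An important example is $\phi(X)=|X|^2$.

\subsection{Assumptions on the rates}
For a local function $G$ of the spins, let $\widehat G(m)$ be its expectation when the spins are independent with mean $m$. It is a polynomial, which is odd or even when $G$ is odd or even under $\sigma\mapsto-\sigma$. We fix an integer $R$ and $M\ge1$.

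\begin{hyp}\label{hyp}
\begin{enumerate}
\item $c_n=c+n^{-1/2}\tilde c$, where $c$ and $\tilde c$ are even functions of $(\sigma_{-R},\dots,\sigma_R)$, $c>0$ and $|\tilde c|\le M$.
\item The polynomial $F=\widehat{-2\sigma_0c}$ satisfies $F'(0)=0$, $b:=-F'''(0)/6>0$, and $F'<0$ on $[-1,1]\setminus\{0\}$.
\item $M^{-1}\le\kappa\le M\sqrt n$.
\end{enumerate}
\end{hyp}

Both $\tilde c$ and $\kappa$ may depend on $n$. We set $\tilde F=\widehat{-2\sigma_0\tilde c}$, $\theta=\tilde F'(0)$ and $\bar c=\widehat c(0)$. Constants $C,c_0>0$ may change from line to line. They depend only on $c,R,M$, and on the parameters $\eps,T$ when these appear. We always take $n$ larger than a threshold with the same dependence. Then $c_n>0$, and $L^n$ has a unique invariant law $\mu^n$.

\begin{ex}
The rate $(1-\gamma\sigma_0\sigma_{-1})(1-\gamma\sigma_0\sigma_1)$ of \cite{DFL} has the reaction term $2(2\gamma-1)m-2\gamma^2m^3$. For $\gamma=\frac12+\frac{\theta}{4\sqrt n}$ the assumptions hold with $b=1/2$ and $\bar c=1$.
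\end{ex}

\subsection{The $\Phi^4$ measure}
Let $V(y)=by^4/4-\theta y^2/2$, let $\beta$ be a standard Brownian bridge on $[0,1]$, and put $Y^a=a+\sqrt{2\bar c/\kappa}\,\beta$ for $a\in\R$. The probability measure $\pi$ on $H$ is defined, up to normalization, by
\begin{equation}\label{defpi}
\int\phi\,d\pi\ \propto\ \int_\R\E\Bigl[\phi(Y^a)\exp\Bigl(-\frac1{2\bar c}\int_\T V(Y^a)\Bigr)\Bigr]da.
\end{equation}

\section{Definition of the field and of the auxiliary diffusion}\label{sdef}

\subsection{The magnetization field}
Let $\ell$ be the power of $2$ such that $n^{7/12}/2<\ell\le n^{7/12}$. For $x\in\Z_n$ we set
$$I_x=\{x,\dots,x+\ell-1\},\qquad m_x=\frac1\ell\sum_{y\in I_x}\sigma_y,\qquad X(\sigma)=(n^{1/4}m_x)_{x\in\Z_n}\in H_n.$$
The field takes values in the convex set $\mathcal K=\{Y\in H_n:|Y|_\infty\le n^{1/4}\}$. If $(\sigma_t)$ is the process generated by $L^n$, we write $X^n_t=X(\sigma_t)$.

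\subsection{A finite difference approximation of the SPDE}
We extend $F$ from $[-1,1]$ to a smooth odd function on $\R$ such that $F'(m)\le-c_0m^2$, with $F'(m)=-m^2$ for $|m|\ge2$. We multiply $\tilde F$ by a smooth, even, compactly supported function equal to $1$ on $[-1,1]$. Then
$$f(y)=n^{3/4}F(n^{-1/4}y)+n^{1/4}\tilde F(n^{-1/4}y)$$
satisfies, uniformly in $n$,
\begin{equation}\label{f}
\begin{gathered}
f'\le C,\qquad yf(y)\le C-c_0y^4,\qquad|f^{(j)}(y)|\le C(1+|y|)^{3-j}\quad(0\le j\le3),\\
|f(y)+V'(y)|\le Cn^{-1/2}(1+|y|)^5.
\end{gathered}
\end{equation}
Let $\Delta_nY_x=n^2(Y_{x+1}-2Y_x+Y_{x-1})$, and let $W^n$ be a standard Wiener process in $(H_n,|\cdot|)$. The auxiliary diffusion is
\begin{equation}\label{sde}
dY_t=\bigl(\kappa\Delta_nY_t+f(Y_t)\bigr)dt+2\sqrt{\bar c}\,dW^n_t.
\end{equation}
Its transition semigroup is denoted by $P_t$, and its generator is
$$\LL^n\Psi(Y)=D\Psi(Y)\bigl(\kappa\Delta_nY+f(Y)\bigr)+\frac{2\bar c}{n}\sum_xD^2\Psi(Y)(\delta_x,\delta_x).$$
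We use the following standard bounds on the discrete heat semigroup $S_t=e^{t\kappa\Delta_n}$. For $0<t\le T$, $1\le p\le q\le\infty$ and $|k|\le\ell$,
\begin{equation}\label{heat}
|S_tv|_q\le Ct^{-\frac12(\frac1p-\frac1q)}|v|_p,\qquad|S_t(\delta_0-\delta_k)|_1\le\frac{C\ell}{n\sqrt{\kappa t}},\qquad\int_0^\infty|S_t(\delta_0-\delta_k)|^2dt\le\frac{\ell}{2\kappa n}.
\end{equation}
The last one follows from $\langle\delta_0-\delta_k,(-\Delta_n)^{-1}(\delta_0-\delta_k)\rangle\le|k|/n$.

\subsection{A priori bounds}
The letter $Z$ stands for a random variable whose moments are all bounded, uniformly in $n$, $\kappa$ and the initial condition. It may change from line to line. The next lemma is the usual loss of memory caused by a cubic damping, see \cite{Cerrai}.

\begin{lemme}\label{down}
For $0<t\le T$, the solution of \eqref{sde} satisfies
$$1+|Y_t|_\infty\le Z\min\bigl(t^{-1/2},1+|Y_0|_\infty\bigr),\qquad1+|Y_t|\le Z(1+|Y_0|).$$
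\end{lemme}

\underline{Proof}
Let $z_t=2\sqrt{\bar c}\int_0^tS_{t-s}dW^n_s$. The increments of this Gaussian field have variance at most $C(|x-x'|/n+|t-t'|^{1/2})$. By Kolmogorov's criterion, $Z_0=1+\sup_{t\le T}|z_t|_\infty$ has bounded moments. The difference $v=Y-z$ solves $\dot v=\kappa\Delta_nv+f(v+z)$.

Evaluating this equation where $|v|$ is maximal and using \eqref{f}, we find that the upper derivative of $|v_t|_\infty$ is at most $-c_0|v_t|_\infty^3$ whenever $|v_t|_\infty\ge CZ_0$. This gives the first bound. Since $f'\le C$, we also have $\frac{d}{dt}|v|^2\le C|v|^2+2|f(z)||v|$, which gives the second one.\qed

\section{Long-time behaviour of the auxiliary diffusion}\label{serg}

Let $V_n(y)=-\int_0^yf$, and let $Y^{a,n}\in H_n$ take the values $Y^a(x/n)$. Equation \eqref{sde} is a gradient system. Its invariant law $\pi^n$ is given by \eqref{defpi} with $(Y^{a,n},V_n)$ in place of $(Y^a,V)$. We write $\bar\phi_n=\int\phi\,d\pi^n$.

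\begin{propo}\label{erg}
For any bounded measurable $u$ on $H_n$ and $t\ge0$,
$$\sup_{H_n}\Bigl|P_tu-\int u\,d\pi^n\Bigr|\le Ce^{-c_0t}\sup_{H_n}|u|.$$
\end{propo}

\underline{Proof}
The drift of \eqref{sde} is one-sided Lipschitz, uniformly in $n$, and the noise is additive. For such an equation, the log-Harnack inequality \cite{RW} bounds the relative entropy between $P_1(Y,\cdot)$ and $P_1(Y',\cdot)$ by $C|Y-Y'|^2$, with $C$ independent of the dimension. By the Bretagnolle--Huber inequality, their total variation distance is at most $1-\frac12e^{-C|Y-Y'|^2}$.

By Lemma \ref{down}, two independent solutions both lie in a fixed ball at time $1$ with probability at least $1/4$, whatever their initial conditions. Hence any two measures $P_2(Y,\cdot)$ and $P_2(Y',\cdot)$ are at distance at most $1-c_0$. Doeblin's argument concludes the proof.\qed

\begin{lemme}\label{static}
For admissible $\phi$, we have $|\bar\phi_n|\le C\|\phi\|$ and $|\bar\phi_n-\int\phi\,d\pi|\le Cn^{-1/2}\|\phi\|$.
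\end{lemme}

\underline{Proof}
Put $B=\sqrt{2\bar c/\kappa}\,|\beta|_\infty$. Both $V$ and $V_n$ are larger than $c_0y^4-C$. The exponential weights defining $\pi$ and $\pi^n$ are therefore at most $w=C\exp(-c_0(|a|-B)_+^4)$. By \eqref{f}, they differ by at most
$$Cw\,(1+|a|+B)^6\bigl(n^{-1/2}+|Y^a-Y^{a,n}|\bigr).$$
Moreover $|\phi(Y^a)-\phi(Y^{a,n})|\le C\|\phi\|(1+|a|+B)|Y^a-Y^{a,n}|$. The variable $\sqrt n\,|Y^a-Y^{a,n}|$ does not depend on $a$; its moments and those of $B$ are bounded. The normalizing constants are bounded below. It remains to integrate in $a$ and take expectations.\qed

\section{The convergence results}\label{sres}

Assumptions \ref{hyp} are in force, and $\E_\sigma$ refers to the process started from $\sigma$.

\begin{theo}\label{th}
For any $\eps>0$ there exists $C$ such that, for any admissible $\phi$, any configuration $\sigma$ and any $t>0$,
$$\Bigl|\frac1t\int_0^t\E_\sigma\phi(X^n_s)\,ds-\int\phi\,d\pi\Bigr|\le C\|\phi\|\,n^{\eps}\Bigl(n^{-1/12}+\frac1t\Bigr).$$
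\end{theo}

Letting $t\to\infty$ gives the result on the steady state.

\begin{cor}\label{cor}
For any $\eps>0$ and any admissible $\phi$,
$$\Bigl|\int\phi(X(\sigma))\,\mu^n(d\sigma)-\int\phi\,d\pi\Bigr|\le C\|\phi\|\,n^{-1/12+\eps}.$$
In particular, for fixed $\theta$, the following holds under $\mu^n$.
\begin{enumerate}
\item If $\kappa$ is fixed, $X$ converges in law in $L^2(\T)$ to the $\Phi^4$ measure $\pi$. For Lipschitz $g$, the variables $n^{-3/4}\sum_xg(x/n)\sigma_x$ converge jointly in law, and with their second moments, to $\langle Y,g\rangle$ with $Y\sim\pi$.
\item If $\kappa\to\infty$, then $n^{-3/4}\sum_x\sigma_x$ converges in law, and with its second moment, to the density proportional to $e^{-V(a)/2\bar c}$.
\end{enumerate}
\end{cor}

For (1), note that the indicator of an open subset of $H$ is an increasing limit of bounded admissible functions, built from the maps $X\mapsto|X-X_i|^2$. Note also that $n^{-3/4}\sum_xg(x/n)\sigma_x-\langle X,g\rangle=O(n^{-3/4}\ell)=O(n^{-1/6})$. For (2), use $\langle X,1\rangle=n^{-3/4}\sum_x\sigma_x$ and dominated convergence in \eqref{defpi}.

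The same estimates describe the dynamics.

\begin{theo}\label{thdyn}
For any $\eps,T>0$ there exists $C$ such that, for any admissible $\phi$ and any configuration $\sigma$,
$$\int_0^T\bigl|\E_\sigma\phi(X^n_t)-P_t\phi(X(\sigma))\bigr|\,dt\le C\|\phi\|\,n^{-1/12+\eps}.$$
\end{theo}

\begin{rem}
Let $\kappa$ and $\theta$ be fixed, and suppose that $X^n_0$ converges in $H$ to a continuous function $Y_0$. Then $P_t\phi(X_0^n)$ converges to $\E\phi(Y(t))$, where $Y$ solves \eqref{spde} from $Y_0$. Indeed, since $f'\le C$, the initial condition may be replaced by the samples of $Y_0$. Lemma \ref{down} and \eqref{f} then reduce the claim to the convergence of finite differences for Lipschitz coefficients, as in \cite{Gy}.
\end{rem}

\section{Description of the proof}\label{sdesc}

\subsection{Strategy}
Let $\nu$ be the uniform measure on configurations. For a probability density $\rho$ with respect to $\nu$, we write $\E_\rho$ for the expectation under $\rho\nu$, and we set
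$$\Dir(\rho)=\frac1n\sum_y\int\bigl(\sqrt{\rho(\sigma^{y,y+1})}-\sqrt{\rho(\sigma)}\bigr)^2d\nu,\qquad\A(\rho)=1+\E_\rho|X|^2+n^2\Dir(\rho).$$
We show that, on the solution of the Poisson equation, $L^n$ and $\LL^n$ differ by at most $Cn^{-1/12+\eps}\A$. An entropy inequality bounds the time integral of $\A$ by that of $\E|X|^2$. The choice $\phi=|X|^2$ then gives a closed inequality for this last quantity, and a general $\phi$ can be treated afterwards.

\subsection{The Poisson equation in finite dimension}
We say that $\Psi\in\mathcal C^3(H_n)$ is \emph{$K$-regular} if, for all $Y\in\mathcal K$, $0\le j\le3$ and $|k|\le\ell$,
\begin{gather}
|D^j\Psi(Y)(v_1,\dots,v_j)|\le K|v_1|_1\cdots|v_j|_1,\label{K1}\\
\frac1n\sum_x\bigl|D^2\Psi(Y)(\delta_x-\delta_{x+k},\delta_x-\delta_{x+k})\bigr|\le K\frac{\ell}{\kappa n}(1+|Y|^2).\label{K2}
\end{gather}
The second condition expresses a regularization in space. The following result is proved in the Appendix.

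\begin{propo}\label{poisson}
Let $\phi$ be admissible and $\eps,T>0$.
\begin{enumerate}
\item If $w$ is measurable and $|w|\le1$, then $\int_0^Tw(t)P_t\phi\,dt$ is $Cn^\eps\|\phi\|$-regular.
\item The equation $\LL^n\Psi=\bar\phi_n-\phi$ has a $Cn^\eps\|\phi\|$-regular solution.
\end{enumerate}
\end{propo}

\subsection{A replacement lemma}
Let $G$ be a function of $(\sigma_{-R},\dots,\sigma_R)$, bounded by a constant $C$. We denote its window averages by $\overline G_x=\ell^{-1}\sum_{y\in I_x}G(\tau_y\sigma)$.

\begin{lemme}\label{repl}
Let $(g_x)_{x\in\Z_n}$ be functions of $\sigma$ such that, for all $x,y$,
$$|g_x|\le1,\qquad|g_x(\sigma^{y,y+1})-g_x(\sigma)|\le\gamma:=n^{-3/4}\ell^{-1}.$$
For any density $\rho$, the quantity $\mathcal R=\E_\rho\bigl[\frac1n\sum_xg_x\,(\overline G_x-\widehat G(m_x))\bigr]$ satisfies
\begin{equation}\label{even}
|\mathcal R|\le C\bigl(\ell^{-1}+\ell^2\Dir(\rho)\bigr).
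\end{equation}
If $G$ is odd, then
\begin{equation}\label{odd}
|\mathcal R|\le Cn^{-5/6}\A(\rho).
\end{equation}
\end{lemme}

\subsection{Decomposition of the error}
Write $L^n=L^{\rm ex}+L^{\rm fl}$ for the two sums in \eqref{gen}. For $\Psi\in\mathcal C^3(H_n)$, we have $L^n(\Psi\circ X)-(\LL^n\Psi)\circ X=E_1+E_2$, where
\begin{align*}
E_1&=L^{\rm ex}(\Psi\circ X)-D\Psi(X)(\kappa\Delta_nX),\\
E_2&=L^{\rm fl}(\Psi\circ X)-D\Psi(X)f(X)-\frac{2\bar c}n\sum_xD^2\Psi(X)(\delta_x,\delta_x).
\end{align*}

\begin{lemme}[Stirring error]\label{E1}
If $\Psi$ is $K$-regular, then $|E_1|\le CKn^{-1/12}(1+|X|^2)$.
\end{lemme}

\begin{lemme}[Spin-flip error]\label{E2}
If $\Psi$ is $K$-regular, then $|\E_\rho E_2|\le CKn^{-1/12}\A(\rho)$ for any density $\rho$.
\end{lemme}

\begin{lemme}[Entropy production]\label{ent}
Let $\rho_s$ be the density of $\sigma_s$. For any initial configuration and $t>0$,
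$$\int_0^t\A(\rho_s)\,ds\le C\Bigl(1+t+\int_0^t\E_\sigma|X^n_s|^2ds\Bigr).$$
\end{lemme}

\section{Detailed proof of the estimates}\label{sproof}

\subsection{Proof of the replacement lemma}
We write $\Dir=\Dir(\rho)$ and $\A=\A(\rho)$.

\subsubsection{Conditional entropies}
For an interval $B$ of $j$ sites, let $m_B$ be the mean spin in $B$. Let $\mathcal F_B$ be generated by $m_B$ and the spins outside $B$. Let $h_B$ be the relative entropy of $\rho\nu(\cdot|\mathcal F_B)$ with respect to $\nu(\cdot|\mathcal F_B)$.

We use the logarithmic Sobolev inequality for the exclusion process \cite{Yau2,LY}. It states that on an interval of $j$ sites, for any fixed number of $+$ spins, the entropy of a density is at most $Cj^2$ times the sum over the bonds of the mean squared increments of its square root. Denoting by $\operatorname{av}_j$ the average over the $n$ intervals of $j$ sites, we get
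\begin{equation}\label{lsi}
\operatorname{av}_j\E_\rho h_B\le Cj^3\Dir.
\end{equation}

For even $j$, let $B_-,B_+$ be the two halves of $B$, so that $m_{B_\pm}=m_B\pm d_B$. Hoeffding's inequality for sampling without replacement \cite{Hoe} gives $\nu(|d_B|>r\,|\,\mathcal F_B)\le2e^{-jr^2/4}$. The entropy inequality then yields
\begin{equation}\label{d2}
\E_\rho[jd_B^2|\mathcal F_B]\le C(1+h_B).
\end{equation}
Suppose that $|U|\le1+jd_B^2$ and $\E_\nu[U|\mathcal F_B]=0$. Then $\E_\nu[e^{sU}|\mathcal F_B]\le e^{Cs^2}$ for $|s|\le c_0$. The entropy inequality with $|s|=\min(c_0,\sqrt{h_B})$ gives
\begin{equation}\label{centered}
\bigl|\E_\rho[U|\mathcal F_B]\bigr|\le C\bigl(\sqrt{h_B}+h_B\bigr).
\end{equation}

Put $a_j=\operatorname{av}_j\E_\rho m_B^2$. Since $m_{B_-}^2+m_{B_+}^2=2m_B^2+2d_B^2$, \eqref{lsi} and \eqref{d2} imply $a_{j/2}\le a_j+C(j^{-1}+j^2\Dir)$. We have $a_\ell\le n^{-1/2}\A$ and $\Dir\le n^{-2}\A$. Thus, for dyadic $j\le\ell$,
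\begin{equation}\label{aj}
ja_j\le C(\ell a_\ell+1+\ell^3\Dir)\le Cn^{1/12}\A.
\end{equation}

\subsubsection{Dyadic decomposition}
The average of the products of $k$ distinct spins in an interval $B$ of $j$ sites is a polynomial $p_{k,j}(m_B)$. It is given by
$$p_{0,j}=1,\qquad p_{1,j}=m,\qquad(j-k)p_{k+1,j}=jm\,p_{k,j}-k\,p_{k-1,j}.$$
Hence $p_{k,j}$ has the parity of $k$, and for fixed $k$ the coefficients of $p_{k,j}-m^k$ are $O(1/j)$.

Fix a power of two $j_0\ge2R+1$. Expand $G=\sum_AG_A\prod_{x\in A}\sigma_x$, and set $\psi_j=\sum_AG_Ap_{|A|,j}$ for $j\ge j_0$. The coefficients of $\psi_j-\widehat G$ are $O(1/j)$, and $\psi_j$ is odd if $G$ is odd. For an interval $B$ of $j$ sites, define
$$\Gamma_B=\sum_{y\in B}G(\tau_y\sigma)-j_0\psi_{j_0}(m_B)\quad\text{if }j=j_0,$$
$$\Gamma_B=\frac j2\bigl(\psi_{j/2}(m_{B_-})+\psi_{j/2}(m_{B_+})\bigr)-j\psi_j(m_B)\quad\text{if }j=2j_0,4j_0,\dots,\ell.$$
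Summing over the dyadic subintervals of $I_x$ with at least $j_0$ sites, we obtain
\begin{equation}\label{tele}
\overline G_x-\widehat G(m_x)=\frac1\ell\sum_{B\subset I_x}\Gamma_B+(\psi_\ell-\widehat G)(m_x).
\end{equation}
Given the total spin in an interval, all products of $k$ distinct spins of that interval have the same expectation under $\nu$. Consequently $\E_\nu[\Gamma_B|\mathcal F_B]=0$ if $j>j_0$. If $j=j_0$, the same holds with $\mathcal F_{B'}$, where $B'$ is $B$ enlarged by $R$ sites on each side.

\subsubsection{Estimate of each scale}
Any rearrangement of the spins in an interval of $j$ sites is a product of at most $j^2$ exchanges. So $g_x$ differs from $\E_\nu[g_x|\mathcal F_B]$ by at most $j^2\gamma$, and $j^2\gamma\le1$ for $j\le\ell$.

For $j=j_0$, $\Gamma_B$ is bounded, and Pinsker's inequality gives $|\E_\rho g_x\Gamma_B|\le C((\E_\rho h_{B'})^{1/2}+\gamma)$. By \eqref{lsi}, this scale contributes at most $C(\sqrt\Dir+\gamma)$ to $\mathcal R$.

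For $j>j_0$, Taylor's formula gives $|\Gamma_B|\le C(1+jd_B^2)$. From \eqref{d2} and \eqref{centered},
$$|\E_\rho g_x\Gamma_B|\le C\,\E_\rho\bigl[\sqrt{h_B}+h_B+j^2\gamma\bigr].$$
Each window contains $\ell/j$ dyadic intervals of $j$ sites. By \eqref{lsi}, this scale contributes at most $C(\sqrt{j\Dir}+j^2\Dir+j\gamma)$. The last term of \eqref{tele} is $O(1/\ell)$. We sum over $j$ and use $\sqrt{\ell\Dir}\le\ell^{-1}+\ell^2\Dir$ and $\ell\gamma\le\ell^{-1}$. This proves \eqref{even}.

\subsubsection{The odd case}
If $\psi$ is an odd polynomial, then $\psi(m+d)+\psi(m-d)-2\psi(m)$ is odd in $m$, even in $d$, and vanishes at $d=0$. It is therefore divisible by $md^2$. Moreover $|\psi_j(m)-\widehat G(m)|\le C|m|/j$. For $j>j_0$ we thus have the better bound
$$|\Gamma_B|\le C|m_B|(1+jd_B^2).$$
The factor $|m_B|\le1$ is $\mathcal F_B$-measurable, so that
$$|\E_\rho g_x\Gamma_B|\le C\,\E_\rho\bigl[|m_B|\sqrt{h_B}+h_B+j^2\gamma|m_B|\bigr].$$
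By the Cauchy--Schwarz inequality, \eqref{lsi} and \eqref{aj}, scale $j$ contributes at most
$$C\bigl(\sqrt{ja_j\Dir}+j^2\Dir+j\gamma\sqrt{a_j}\bigr)\le C\bigl(n^{-23/24}+j^2n^{-2}+n^{-1}\bigr)\A.$$
There are $O(\log n)$ scales, and $\sum_jj^2n^{-2}\le Cn^{-5/6}$. Scale $j_0$ contributes at most $Cn^{-1}\A$. The last term of \eqref{tele} contributes at most $C\sqrt{a_\ell}/\ell\le Cn^{-5/6}\A$. This proves \eqref{odd}.\qed

\subsection{Control of the stirring error}
The exchange of $\sigma_y$ and $\sigma_{y+1}$ changes $X$ by
\begin{equation}\label{jump}
\gamma\,(\sigma_{y+1}-\sigma_y)(\delta_{y+1-\ell}-\delta_{y+1}),
\end{equation}
which has $L^1$ norm at most $4\gamma$. We expand $\Psi$ to third order along this increment; the corresponding segment lies in $\mathcal K$.

Since $L^{\rm ex}X=\kappa\Delta_nX$, the first order terms add up to $D\Psi(X)(\kappa\Delta_nX)$. By \eqref{K2}, the second order terms are bounded by
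$$C\kappa n^3\gamma^2K\frac{\ell}{\kappa n}(1+|X|^2)=CK\frac{\sqrt n}{\ell}(1+|X|^2).$$
By \eqref{K1}, the remainders are bounded by $CK\kappa n^3\gamma^3\le CKn^{-1/2}$. As $\sqrt n/\ell\le2n^{-1/12}$, Lemma \ref{E1} follows.\qed

\subsection{Control of the spin-flip error}
Let $I'_y=\{x:y\in I_x\}$ and $q_y=\ell^{-1}\sum_{x\in I'_y}\delta_x$. The flip of $\sigma_y$ changes $X$ by $-2\sigma_yn^{-3/4}q_y$, and $|q_y|_1=1$. Put $G=-2\sigma_0c_n$, $g_x=D\Psi(X)\delta_x$ and $g'_x=D^2\Psi(X)(\delta_x,\delta_x)$. Taylor's formula and \eqref{K1} give
$$L^{\rm fl}(\Psi\circ X)=\frac{n^{3/4}}n\sum_xg_x\overline G_x+\frac2n\sum_yc_n(\tau_y\sigma)D^2\Psi(X)(q_y,q_y)+O(Kn^{-3/4}).$$
By \eqref{K1} and \eqref{jump}, both $g_x/4K$ and $g'_x/4K$ satisfy the assumptions of Lemma \ref{repl}.

\subsubsection{The drift}
By construction $f(X_x)=n^{3/4}\widehat G(m_x)$, and $G$ is odd. So \eqref{odd} gives
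$$\Bigl|\E_\rho\Bigl[\frac{n^{3/4}}n\sum_xg_x\overline G_x-D\Psi(X)f(X)\Bigr]\Bigr|\le CKn^{3/4-5/6}\A(\rho)=CKn^{-1/12}\A(\rho).$$

\subsubsection{The noise}
We have the identity
$$\frac1\ell\sum_{x\in I'_y}g'_x-D^2\Psi(X)(q_y,q_y)=\frac1{2\ell^2}\sum_{x,x'\in I'_y}D^2\Psi(X)(\delta_x-\delta_{x'},\delta_x-\delta_{x'}).$$
By \eqref{K2}, the second order term is therefore equal to $\frac2n\sum_xg'_x\,\overline{(c_n)}_x$, up to an error at most $CKn^{-5/12}(1+|X|^2)$. By \eqref{even}, replacing $\overline{(c_n)}_x$ with $\widehat{c_n}(m_x)$ changes the expectation by at most $CKn^{-7/12}\A(\rho)$. Finally, $\widehat c$ is even, so $|\widehat{c_n}(m_x)-\bar c|\le Cn^{-1/2}(1+X_x^2)$. Lemma \ref{E2} follows.\qed

\subsection{Control of the entropy production}
For $s>0$ the density $\rho_s$ is positive, and $\frac d{ds}\int\rho_s\log\rho_s\,d\nu=\int\rho_sL^n\log\rho_s\,d\nu$. As in \cite{Yau}, we use $a\log(a'/a)\le2\sqrt a(\sqrt{a'}-\sqrt a)$ for the exchanges, and $a\log(a'/a)\le a'-a$ for the flips. With $G_0(\sigma)=c_n(\sigma^0)-c_n(\sigma)$, this gives
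$$\frac d{ds}\int\rho_s\log\rho_s\,d\nu\le-\kappa n^3\Dir(\rho_s)+\sqrt n\sum_y\E_{\rho_s}G_0(\tau_y\sigma).$$
The function $G_0$ is even and has mean zero under $\nu$, hence $|\widehat{G_0}(m)|\le Cm^2$. By \eqref{even} with $g_x=1$, the last term is at most
$$Cn^{3/2}\bigl(n^{-1/2}\E_{\rho_s}|X|^2+\ell^{-1}+\ell^2\Dir(\rho_s)\bigr).$$
Since $n^{3/2}\ell^2\le n^{8/3}$, for large $n$ we obtain
$$\frac d{ds}\int\rho_s\log\rho_s\,d\nu\le-\frac{\kappa}{2}n^3\Dir(\rho_s)+Cn\bigl(1+\E_{\rho_s}|X|^2\bigr).$$
The entropy lies between $0$ and $n\log2$. Integrating in time and dividing by $n$ proves Lemma \ref{ent}.\qed

\subsection{Conclusion}
We may assume $\eps<1/12$. Let $\Psi$ be given by Proposition \ref{poisson}(2). Dynkin's formula reads
$$\E_\sigma\Psi(X^n_t)-\Psi(X^n_0)=\int_0^t\bigl(\bar\phi_n-\E_\sigma\phi(X^n_s)\bigr)ds+\int_0^t\E_{\rho_s}[E_1+E_2]\,ds.$$
By Lemmas \ref{E1} and \ref{E2},
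\begin{equation}\label{main}
\Bigl|\int_0^t\bigl(\E_\sigma\phi(X^n_s)-\bar\phi_n\bigr)ds\Bigr|\le C\|\phi\|\,n^\eps\Bigl(1+n^{-1/12}\int_0^t\A(\rho_s)\,ds\Bigr).
\end{equation}
Take first $\phi(X)=|X|^2$, for which $\bar\phi_n\le C$. With Lemma \ref{ent}, we find
$$\int_0^t\A(\rho_s)\,ds\le C(t+n^\eps)+Cn^{-1/12+\eps}\int_0^t\A(\rho_s)\,ds.$$
The integral is finite because the state space is finite. For large $n$ the last term can be absorbed, so that
\begin{equation}\label{apriori}
\int_0^t\A(\rho_s)\,ds\le C(t+n^\eps).
\end{equation}
Theorem \ref{th} follows from \eqref{main} for a general $\phi$, \eqref{apriori} and Lemma \ref{static}.

For Theorem \ref{thdyn}, let $w$ be continuous on $[0,T]$ with $|w|\le1$, and set $\Psi_s=\int_s^Tw(t)P_{t-s}\phi\,dt$. Then $(\partial_s+\LL^n)\Psi_s=-w(s)\phi$ and $\Psi_T=0$. By Proposition \ref{poisson}(1), each $\Psi_s$ is $Cn^\eps\|\phi\|$-regular. Dynkin's formula, Lemmas \ref{E1} and \ref{E2}, and \eqref{apriori} give
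$$\Bigl|\int_0^Tw(t)\bigl(\E_\sigma\phi(X^n_t)-P_t\phi(X(\sigma))\bigr)dt\Bigr|\le C\|\phi\|\,n^{-1/12+2\eps}.$$
We take the supremum over $w$ and rename $\eps$.\qed

\appendix
\section{Bounds for the finite-dimensional Poisson equation}

We prove Proposition \ref{poisson}, assuming $\|\phi\|\le1$. Let $J_{s,t}$ be the propagator of $\dot v=\kappa\Delta_nv+f'(Y_t)v$. Since $f'\le C$, the Feynman--Kac formula shows that $J_{s,t}$ has a nonnegative kernel, bounded by $C$ times that of $S_{t-s}$. So $J_{s,t}$ satisfies the first estimate in \eqref{heat}. In particular $|J_{s,t}v|\le C(t-s)^{-1/4}|v|_1$.

The derivatives of $Y_t$ with respect to $Y_0$, in the directions $v_1,v_2,v_3$, are
\begin{gather*}
\eta^i_t=J_{0,t}v_i,\qquad\zeta^{ij}_t=\int_0^tJ_{s,t}\bigl[f''(Y_s)\eta^i_s\eta^j_s\bigr]ds,\\
\xi_t=\int_0^tJ_{s,t}\Bigl[f'''(Y_s)\eta^1_s\eta^2_s\eta^3_s+f''(Y_s)\sum\eta^i_s\zeta^{jk}_s\Bigr]ds,
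\end{gather*}
where the sum runs over the three splittings of $\{1,2,3\}$. The estimates below justify differentiation under the expectation. With the derivatives of $\phi$ evaluated at $Y_t$, we have
\begin{equation}\label{chain}
\begin{gathered}
DP_t\phi(v_1)=\E D\phi(\eta^1_t),\qquad D^2P_t\phi(v_1,v_2)=\E\bigl[D^2\phi(\eta^1_t,\eta^2_t)+D\phi(\zeta^{12}_t)\bigr],\\
D^3P_t\phi(v_1,v_2,v_3)=\E\Bigl[D^3\phi(\eta^1_t,\eta^2_t,\eta^3_t)+\sum D^2\phi(\eta^i_t,\zeta^{jk}_t)+D\phi(\xi_t)\Bigr].
\end{gathered}
\end{equation}
By Lemma \ref{down}, $|D\phi(Y_t)|\le Zt^{-1/2}$ for $t\le T$.

\subsection{Proof of (1): directions in $L^1$}
Let $Y_0\in\mathcal K$, $|v_i|_1\le1$ and $0<\eps<1/8$. Interpolating between the two sup norm bounds of Lemma \ref{down}, we get
\begin{equation}\label{interp}
1+|Y_s|_\infty\le Zn^\eps s^{-1/2+2\eps}.
\end{equation}
It follows that $|P_t\phi(Y_0)|\le Cn^{2\eps}t^{-1+4\eps}$. Next,
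$$|\eta^i_s|\le Cs^{-1/4},\qquad|\eta^i_s|_\infty\le C\min(n,s^{-1/2})\le Cn^{2\eps}s^{-1/2+\eps}.$$
Using \eqref{f}, we obtain successively
\begin{align*}
|\zeta^{ij}_t|&\le Zn^\eps\int_0^t(t-s)^{-1/4}s^{-1+2\eps}ds\le Zn^\eps t^{-1/4},\\
|\xi_t|&\le Zn^{2\eps}\int_0^t(t-s)^{-1/4}s^{-1+\eps}ds\le Zn^{2\eps}t^{-1/4}.
\end{align*}
The three derivatives in \eqref{chain} are thus bounded by $Cn^{2\eps}t^{-3/4}$. Integration in time gives \eqref{K1}, with $K=Cn^{2\eps}$.

\subsection{Proof of (1): regularization in space}
Let $v_x=\delta_x-\delta_{x+k}$, $\eta^x_s=J_{0,s}v_x$ and $e(s)=|S_sv_0|^2$. Duhamel's formula gives
$$\eta^x_s=S_sv_x+r^x_s,\qquad r^x_s=\int_0^sJ_{u,s}\bigl[f'(Y_u)S_uv_x\bigr]du.$$
The map $x\mapsto|f'(Y_u)S_uv_x|_1$ is a convolution. Its $L^2$ norm is therefore at most $|f'(Y_u)|\,|S_uv_0|_1$. By \eqref{f}, Lemma \ref{down} and \eqref{interp},
$$|f'(Y_u)|\le C(1+|Y_u|_\infty)(1+|Y_u|)\le Zn^\eps u^{-1/2+2\eps}(1+|Y_0|).$$
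Minkowski's inequality and the second estimate in \eqref{heat} give
\begin{equation}\label{r}
\Bigl(\frac1n\sum_x|r^x_s|^2\Bigr)^{1/2}\le Z\frac{n^\eps\ell}{n\sqrt\kappa}(1+|Y_0|)\int_0^s(s-u)^{-1/4}u^{-1+2\eps}du\le Z\frac{n^\eps\ell}{n\sqrt\kappa}(1+|Y_0|)\,s^{-1/4}.
\end{equation}
The integral $\int_s^Tt^{-1/2}(t-s)^{-1/4}dt$ is bounded. Hence \eqref{chain} and Fubini's theorem yield
$$\int_0^T\frac1n\sum_x\bigl|D^2P_t\phi(v_x,v_x)\bigr|dt\le\E\Bigl[Z\int_0^T\frac1n\sum_x\bigl|(1+|Y_s(\cdot)|)(\eta^x_s)^2\bigr|_1ds\Bigr],$$
where $|Y_s(\cdot)|$ is the pointwise absolute value. We use $(\eta^x_s)^2\le2(S_sv_x)^2+2(r^x_s)^2$.

By translation invariance, the first part contributes $2(1+|Y_s|_1)e(s)\le Z(1+|Y_0|)e(s)$ to the integrand. By \eqref{interp} and \eqref{r}, the second part contributes at most
$$Zn^{3\eps}\frac{\ell^2}{\kappa n^2}(1+|Y_0|^2)\,s^{-1+2\eps}.$$
The last estimate in \eqref{heat} now gives \eqref{K2}, with $K=Cn^{3\eps}$. As $\eps$ is arbitrary, (1) is proved.

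\subsection{Proof of (2)}
Let now $Y_0\in H_n$ be arbitrary, $|v_i|\le1$ and $t\le1$. Then $|\eta^i_s|\le C$, $|\eta^i_s|_\infty\le Cs^{-1/4}$ and $1+|Y_s|_\infty\le Zs^{-1/2}$. The formulas for $\zeta$ and $\xi$ give $|\zeta^{ij}_t|+|\xi_t|\le Z$.

For bounded $u$, the Bismut--Elworthy--Li formula \cite{EL} reads
$$DP_tu(Y_0)v_1=\frac1{2t\sqrt{\bar c}}\,\E\Bigl[u(Y_t)\int_0^t\langle\eta^1_s,dW^n_s\rangle\Bigr].$$
We use it as it stands, and after one or two differentiations in $Y_0$. By the It\^o isometry, $P_{1/4}$ maps $\mathcal C^j_b(H_n)$ into $\mathcal C^{j+1}_b(H_n)$ for $j=0,1,2$, with norms bounded uniformly in $n$ and $\kappa$.

By Lemma \ref{down}, $|P_{1/4}\phi|\le C$ on $H_n$. By Proposition \ref{erg}, the series
$$\chi_0=\sum_{k\ge0}\bigl(P_{k+1/4}\phi-\bar\phi_n\bigr)$$
converges uniformly, and $|\chi_0|\le C$. Therefore $\chi=P_{3/4}\chi_0=\sum_{k\ge1}(P_k\phi-\bar\phi_n)$ is bounded in $\mathcal C^3_b(H_n)$.

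The function $\phi'=\phi-\bar\phi_n+\chi$ is thus admissible on $H_n$, with $\|\phi'\|\le C$, and $P_1\phi'=\chi$. Set $\Psi=\int_0^1P_t\phi'\,dt$. Then
$$\LL^n\Psi=P_1\phi'-\phi'=\bar\phi_n-\phi.$$
The proof of (1) involves only the restriction of the test function to $H_n$, so $\Psi$ is $Cn^\eps$-regular.\qed

\begin{thebibliography}{99}
\bibitem{BPRS} L. Bertini, E. Presutti, B. R\"udiger, E. Saada, Dynamical fluctuations at the critical point: convergence to a nonlinear stochastic PDE, \emph{Theory Probab. Appl.} 38 (1993).
\bibitem{BK} C.-E. Br\'ehier, M. Kopec, Approximation of the invariant law of SPDEs: error analysis using a Poisson equation for a full-discretization scheme, arXiv preprint (2013).
\bibitem{CLT} L. Cardoso, C. Landim, K. Tsunoda, Critical stationary fluctuations in reaction--diffusion processes, preprint (2026).
\bibitem{Cerrai} S. Cerrai, \emph{Second Order PDE's in Finite and Infinite Dimension}, Lecture Notes in Math. 1762, Springer (2001).
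\bibitem{DL} B. Dagallier, C. Landim, Critical dynamical fluctuations in reaction-diffusion processes, preprint (2025).
\bibitem{DFL} A. De Masi, P. A. Ferrari, J. L. Lebowitz, Reaction-diffusion equations for interacting particle systems, \emph{J. Stat. Phys.} 44 (1986).
\bibitem{EL} K. D. Elworthy, X.-M. Li, Formulae for the derivatives of heat semigroups, \emph{J. Funct. Anal.} 125 (1994).
\bibitem{FR} J. Fritz, B. R\"udiger, Time dependent critical fluctuations of a one dimensional local mean field model, \emph{Probab. Theory Related Fields} 103 (1995).
\bibitem{GLP} G. Giacomin, J. L. Lebowitz, E. Presutti, Deterministic and stochastic hydrodynamic equations arising from simple microscopic model systems, in \emph{Stochastic Partial Differential Equations: Six Perspectives}, AMS (1999).
\bibitem{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
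\bibitem{GJMM} P. Gon\c calves, M. Jara, R. Marinho, O. Menezes, CLT for NESS of a reaction-diffusion model, \emph{Probab. Theory Related Fields} (2024).
\bibitem{GMW} P. Grazieschi, K. Matetski, H. Weber, The dynamical Ising-Kac model in 3D converges to $\Phi^4_3$, \emph{Probab. Theory Related Fields} (2025).
\bibitem{GJH} G. Grinstein, C. Jayaprakash, Y. He, Statistical mechanics of probabilistic cellular automata, \emph{Phys. Rev. Lett.} 55 (1985).
\bibitem{Gy} I. Gy\"ongy, Lattice approximations for stochastic quasi-linear parabolic partial differential equations driven by space-time white noise I, \emph{Potential Anal.} 9 (1998).
\bibitem{HI} M. Hairer, M. Iberti, Tightness of the Ising--Kac model on the two-dimensional torus, \emph{J. Stat. Phys.} 171 (2018).
\bibitem{Hoe} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).
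\bibitem{JM} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.
\bibitem{LS} C. Landim, S. Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.
\bibitem{LY} T.-Y. Lee, H.-T. Yau, Logarithmic Sobolev inequality for some models of random walks, \emph{Ann. Probab.} 26 (1998).
\bibitem{MST} J. C. Mattingly, A. M. Stuart, M. V. Tretyakov, Convergence of numerical time-averaging and stationary measures via Poisson equations, \emph{SIAM J. Numer. Anal.} 48 (2010).
\bibitem{MW} J.-C. Mourrat, H. Weber, Convergence of the two-dimensional dynamic Ising-Kac model to $\Phi^4_2$, \emph{Comm. Pure Appl. Math.} 70 (2017).
\bibitem{RW} M. R\"ockner, F.-Y. Wang, Log-Harnack inequality for stochastic differential equations in Hilbert spaces and its consequences, \emph{Infin. Dimens. Anal. Quantum Probab. Relat. Top.} 13 (2010).
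\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg-Landau models, \emph{Lett. Math. Phys.} 22 (1991).
\bibitem{Yau2} H.-T. Yau, Logarithmic Sobolev inequality for generalized simple exclusion processes, \emph{Probab. Theory Related Fields} 109 (1997).
\end{thebibliography}

\end{document}
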